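\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cM{\mathcal{M}}
\newcommand\fmin{f_{\min}}
\newcommand\fmax{f_{\max}}

\title{Sharp convergence rates for the sum-of-squares hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The sum-of-squares hierarchy bounds the minimum of a polynomial on a compact semialgebraic set from below by means of certificates of degree $r$.
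Even on the sphere, the ball, and the cube, the known error estimates for general polynomials stop at $O(r^{-2})$, and the true order has been an open question.
We show that it is $r^{-4}$.
The upper bound holds for every Archimedean problem whose active constraints have linearly independent gradients at the minimizers.
If this independence holds at all feasible points, the bound is attained by quartic polynomials whenever the set has dimension at least three or has a corner.
For such sets defined by inequalities, and for spheres, every positive polynomial $f$ of degree $d$ has a Putinar certificate of degree $O(d(\fmax/\fmin)^{1/4})$.
The proof passes the second-order barrier of positive linear operators by a nonlinear, patchwise construction that preserves positivity.
\end{abstract}

\section{Introduction}
\label{Sec:Introduction}
The subject of this paper is the speed of convergence of semidefinite relaxations in polynomial optimization.
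Given real polynomials $f$, $g_1,\dots,g_m$, $h_1,\dots,h_\ell$ in $n$ variables, our model problem is
\begin{equation}
\label{model}
\fmin=\min_{x\in X}f(x),\qquad X=\{x\in\R^n: g_i(x)\ge0,\ h_j(x)=0\text{ for all }i,j\}.
\end{equation}
Let $\cQ_r$ consist of the polynomials
\begin{equation}
\label{module}
\sigma_0+\sum_{i=1}^m\sigma_ig_i+\sum_{j=1}^\ell q_jh_j,
\end{equation}
where the $\sigma_i$ are sums of squares of polynomials, the $q_j$ are polynomials, and each term has degree at most $r$.
The sum-of-squares hierarchy~\cite{Lasserre,Parrilo} is the sequence of lower bounds
\begin{equation*}
f_r=\sup\{\lambda\in\R: f-\lambda\in\cQ_r\},
\end{equation*}
each of which is the value of a semidefinite program.
Under the Archimedean condition of Section~\ref{Sec:Pre}, Putinar's theorem~\cite{Putinar} gives $f_r\to\fmin$.
Admitting products of the $g_i$ in~\eqref{module} leads to the stronger Schm\"udgen-type hierarchy.

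Two instances of~\eqref{model} have received particular attention.
The choice
\begin{equation}
\label{cube}
X=[-1,1]^n,\qquad g_i=1-x_i^2,\quad 1\le i\le n,
\end{equation}
gives box-constrained optimization, while
\begin{equation}
\label{sphere}
X=S^{n-1},\qquad h_1=|x|^2-1,
\end{equation}
is tied to uniform denominators in Hilbert's seventeenth problem~\cite{Reznick}.

There is an extensive literature on the error $\fmin-f_r$.
For general sets, a logarithmic rate was proved in~\cite{NS} and an algebraic one in~\cite{BM}.
When the gradients of the active constraints are linearly independent, the rate $O(r^{-1/10})$ was obtained in~\cite{BMP}; see~\cite{TT} for faster rates in the Schm\"udgen-type setting.
On the sphere, the estimate $O(r^{-1})$ of~\cite{Reznick} was improved to $O(r^{-2})$ by Fang and Fawzi~\cite{FF}.
The order $r^{-2}$ was then reached on the ball, and for the Schm\"udgen-type hierarchy on the simplex and the cube~\cite{LS,Slot}.
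For~\eqref{cube} with the cones $\cQ_r$, Baldi and Slot~\cite{BS} proved an upper bound of order $r^{-1}$ and a lower bound of order $r^{-8}$; the former was improved to $r^{-2}$, up to logarithms, in~\cite{GKV}.
Finite or exponential convergence is known under second-order nondegeneracy of the minimizers~\cite{BR,Nie}.
Without such hypotheses on $f$, the correct order has, as far as we know, remained open for both~\eqref{cube} and~\eqref{sphere}; see~\cite{BS} and the survey~\cite{LSsurvey} for discussions of the gap.

The estimates of order $r^{-2}$ come from positive linear operators, which by Korovkin's theorem cannot approximate at a higher order~\cite{DL}.
A barrier of the same kind exists for finite elements~\cite{NW}.
In his analysis of Schwarz methods for fourth-order variational inequalities, Park~\cite{Park} proposed to pass it by a nonlinear construction.
On each patch, either the function is \emph{biased} toward one direction and is treated by a one-dimensional argument, or a trivial local choice suffices.
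The local pieces are then joined by a nonnegative partition of unity.

In this paper, we use a similar scheme for positivity certificates and prove that
\begin{equation}
\label{main}
\fmin-f_r=O(r^{-4})
\end{equation}
whenever the active gradients are linearly independent at the minimizers (Theorem~\ref{Thm:rate}).
The minimizers may be degenerate and need not be isolated.
The exponent $4$ cannot be improved (Theorem~\ref{Thm:lower}).
In particular, the worst-case error is of exact order $r^{-4}$ for~\eqref{cube} with $n\ge2$ and for~\eqref{sphere} with $n\ge4$.
We also show that the error depends on the degree $d$ of $f$ only through $d/r$ (Theorem~\ref{Thm:degree}).

We take only the idea of passing the barrier nonlinearly from~\cite{Park}, and none of its results.
The local step suited to sums of squares is the classical dimension reduction of Fefferman and Phong~\cite{FP}.
The idea of approximating a smooth sum of squares by a polynomial one was used by Bach and Rudi~\cite{BR} in the nondegenerate case.
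What makes~\eqref{main} possible is a version of the Fefferman--Phong decomposition that controls four derivatives of its Gram kernel and respects the parities required by~\eqref{module}.

Section~\ref{Sec:Pre} fixes the assumptions and introduces slack variables.
Section~\ref{Sec:Linear} collects two linear tools.
The nonlinear decomposition and the upper bounds are given in Section~\ref{Sec:Nonlinear}, and the lower bounds in Section~\ref{Sec:Lower}.
Section~\ref{Sec:Examples} returns to~\eqref{cube} and~\eqref{sphere}.
The proof of the key lemma (Lemma~\ref{Lem:key}) is postponed to Section~\ref{Sec:Key}, and Section~\ref{Sec:Conclusion} lists what remains open.

\section{Preliminaries}
\label{Sec:Pre}
In this section, we state our assumptions and rewrite~\eqref{module} as a sum of squares on a real algebraic set.

We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$.
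Unless stated otherwise, constants depend only on $n$ and on the constraints, and not on $f$ or the integers $d,r\ge1$.
The supremum norm on a set $E$ is $\|\cdot\|_E$, and $\fmax=\max_Xf$.

\subsection{Constraints}
The following is assumed throughout.

\begin{assumption}
\label{Ass:arch}
The set $X$ is nonempty, and $\cQ=\bigcup_r\cQ_r$ is Archimedean, that is, $A-|x|^2\in\cQ$ for some $A>0$.
\end{assumption}

For every polynomial $p$, there is then a constant $A_p$ with $A_p-p\in\cQ$~\cite[Chapter~5]{Marshall}.
After dilating $x$ and multiplying the $g_i$ by positive numbers, we may therefore suppose that
\begin{equation}
\label{normal}
1-x_j^2\in\cQ\quad(1\le j\le n),\qquad 1-g_i\in\cQ\quad(1\le i\le m).
\end{equation}

\begin{definition}
A point $x\in X$ is \emph{regular} if the vectors $\nabla h_j(x)$, $1\le j\le\ell$, together with the vectors $\nabla g_i(x)$ for which $g_i(x)=0$, are linearly independent.
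We call $X$ regular if all its points are regular.
Its dimension is then $D=n-\ell$.
\end{definition}

\subsection{Slack variables}
Let $N=n+m$ and $\xi=(x,s)\in\R^n\times\R^m$, and put
\begin{equation*}
G(\xi)=(g_1-s_1^2,\dots,g_m-s_m^2,h_1,\dots,h_\ell),\qquad Y=\{\xi:G(\xi)=0\},\qquad B=[-1,1]^N.
\end{equation*}
The set $Y$ projects onto $X$, and $Y\subset B$ by~\eqref{normal}.

\begin{definition}
\label{Def:admissible}
Suppose that some coordinates of a Euclidean space are \emph{marked}.
A set or a function is \emph{symmetric} if it is invariant under the change of sign of each marked coordinate.
A function is \emph{admissible} if it is symmetric, or if it is odd in one marked coordinate and even in all the other marked coordinates.
\end{definition}

In $\R^N$, we mark $s_1,\dots,s_m$.
For a symmetric polynomial $P$, let $P^\flat\in\R[x]$ be obtained by substituting $g_i(x)$ for $s_i^2$.
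This is a ring homomorphism with $\deg P^\flat\lesssim\deg P$.
If $p$ is an admissible polynomial, then $(p^2)^\flat$ is a square or $g_i$ times a square.
Each $G_l^\flat$ is either zero or one of the $h_j$.
Hence
\begin{equation}
\label{descent}
\Big(\sum_jp_j^2+\sum_lb_lG_l\Big)^\flat\in\cQ_{Cr}
\end{equation}
for admissible polynomials $p_j$ and symmetric polynomials $b_l$ of degree at most $r$.
Conversely, every element of $\cQ_r$ agrees on $Y$ with a sum of squares of admissible polynomials of degree $\lesssim r$.

Let $x^0$ be a regular point, with active constraints $g_1,\dots,g_a$, say.
Let $\xi^0\in Y$ be the point over $x^0$ with $s\ge0$.
Choose affine functions $u_{a+1},\dots,u_D$ that vanish at $x^0$ and whose gradients complete those of $g_1,\dots,g_a,h_1,\dots,h_\ell$ at $x^0$ to a basis.
Define
\begin{equation}
\label{chart}
\Theta(\xi)=(z,w),\qquad z=(s_1,\dots,s_a,u_{a+1}(x),\dots,u_D(x)),\qquad w=G(\xi).
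\end{equation}
A vector in the kernel of $d\Theta(\xi^0)$ has $ds_1=\dots=ds_a=0$ and $dx=0$.
It also has $ds_i=0$ for $i>a$, because $s_i^0>0$.
Thus $\Theta$ maps a neighborhood of $\xi^0$ diffeomorphically onto a product of two balls centered at the origin, and $Y$ corresponds to $w=0$.
We mark $z_1,\dots,z_a$; the map $\Theta$ commutes with the corresponding sign changes.
If $X$ is regular, then $Y$ is a compact analytic manifold without boundary.

\section{Linear constructions}
\label{Sec:Linear}
In this section, we prepare two linear tools on the cube $B$.
The first turns smooth identities into approximate polynomial identities, and the second absorbs the resulting error.

\subsection{Polynomial smoothing}
Fix a real Schwartz function $K$ on $\R^N$ whose Fourier transform is even in each variable, supported in $B$, and equal to $1$ near the origin.
Let $K_r=r^NK(r\,\cdot)$.
For $u\in C(B)$, define $L_ru$ by
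\begin{equation*}
(L_ru)(\cos\theta)=\int_{\R^N}K_r(t)\,u(\cos(\theta-t))\,dt,
\end{equation*}
where the cosine acts componentwise.
Then $L_ru$ is a polynomial of degree at most $r$ in each variable.
Since convolution commutes with $\theta_i\mapsto\theta_i+\pi$, the operator $L_r$ preserves parity in each variable.

The \emph{Gram kernel} of a locally finite family of functions $(\varphi_j)$ is
\begin{equation*}
H(\xi,\xi')=\sum_j\varphi_j(\xi)\varphi_j(\xi').
\end{equation*}

\begin{lemma}
\label{Lem:smooth}
Let $u\in C^4(B)$, and let $H$ be the Gram kernel of finitely many $\varphi_j\in C^4(B)$.
Then
\begin{subequations}
\begin{align}
\|L_ru-u\|_B&\lesssim r^{-4}\|u\|_{C^4},\label{sm1}\\
\Big\|\sum_j(L_r\varphi_j)^2-\sum_j\varphi_j^2\Big\|_B&\lesssim r^{-4}\|H\|_{C^4(B\times B)},\label{sm2}\\
\|L_r(G_lu)-G_lL_ru\|_B&\lesssim r^{-4}\|u\|_{C^3}+r^{-5}\|u\|_{C^4}.\label{sm3}
\end{align}
\end{subequations}
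\end{lemma}
\begin{proof}
The function $K$ has integral one, and all its higher moments vanish.
Taylor's formula gives
\begin{equation}
\label{taylor}
\Big|\int K_r(t)v(t)\,dt-v(0)\Big|\lesssim\int|K_r(t)|\,|t|^4\sup_{|t'|\le|t|}|\nabla^4v(t')|\,dt,
\end{equation}
and~\eqref{sm1} follows.
The function $\sum_j(L_r\varphi_j)^2$ is the restriction of $(L_r\otimes L_r)H$ to the diagonal, so~\eqref{sm2} follows from~\eqref{sm1} in $2N$ variables.
For~\eqref{sm3}, use~\eqref{taylor} with
\begin{equation*}
v(t)=\big[G_l(\cos(\theta-t))-G_l(\cos\theta)\big]\,u(\cos(\theta-t)).
\end{equation*}
Here $v(0)=0$ and $|\nabla^4v(t)|\lesssim\|u\|_{C^3}+|t|\,\|u\|_{C^4}$.
\end{proof}

\subsection{Certificates for bounded polynomials}
Let $\cM_r$ be the cone~\eqref{module} for the constraints $1-\xi_i^2\ge0$, $1\le i\le N$.
The next lemma is a variant of the kernel method~\cite{FF,GKV,LS}.
We write the Jackson kernel as a difference of two squares, which avoids products of constraints at the price of a constant factor.

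\begin{lemma}
\label{Lem:absorb}
Every polynomial $R$ of degree at most $r$ on $\R^N$ satisfies
\begin{equation*}
2\cdot3^N\|R\|_B+R\in\cM_{Cr}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\Delta(\theta)=\sum_{|k|\le M}e^{ik\theta}$, $Z=\int_{-\pi}^\pi\Delta^4$, and $J=\Delta^4/Z$.
The Jackson kernel $J$ satisfies $\int_{-\pi}^\pi|\theta|J\lesssim1/M$~\cite{DL}.
Consider the trigonometric polynomials in $N$ variables that are even and of degree at most $r$ in each variable.
Convolution with $J^{\otimes N}$ maps this space into itself.
By Bernstein's inequality, it differs from the identity by $O(r/M)$ in the operator norm induced by the supremum norm.
For a suitable $M\approx r$, the space therefore contains an element $T$ with $\|T\|_\infty\le2\|R\|_B$ and
\begin{equation}
\label{reproduce}
R(\cos\theta)=\int_{[-\pi,\pi]^N}T(y)\prod_{i=1}^N\frac{J(\theta_i+y_i)+J(\theta_i-y_i)}2\,dy.
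\end{equation}

For scalar $\theta$ and $y$, put $\Delta_\pm=\Delta(\theta\pm y)$.
The functions
\begin{equation*}
U_y=\frac{\Delta_+^2+\Delta_-^2}{\sqrt{2Z}},\qquad V_y=\frac{\Delta_+\Delta_-}{\sqrt Z}
\end{equation*}
are even in $\theta$, so they are polynomials of degree at most $2M$ in $\cos\theta$.
Moreover,
\begin{equation*}
U_y^2-V_y^2=\frac{\Delta_+^4+\Delta_-^4}{2Z},\qquad U_y^2+V_y^2\le3\,\frac{\Delta_+^4+\Delta_-^4}{2Z}.
\end{equation*}
Thus $S=\int_{-\pi}^\pi(U_y^2+V_y^2)\,dy$ is a univariate sum of squares with $S\le3$ on $[-1,1]$.
Expanding the product in~\eqref{reproduce}, we see that
$2\|R\|_B\prod_iS(\xi_i)+R(\xi)$
is an integral of squares of degree $\lesssim r$ with the nonnegative weights $2\|R\|_B\pm T(y)$.
It has a positive semidefinite Gram matrix and is therefore a sum of squares.
Finally,
\begin{equation*}
3^N-\prod_{i=1}^NS(\xi_i)=\sum_{i=1}^N3^{N-i}\,(3-S(\xi_i))\prod_{k<i}S(\xi_k)\in\cM_{Cr}.
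\end{equation*}
Indeed, by the Markov--Luk\'acs theorem, $3-S(t)=\sigma(t)+(1-t^2)\sigma'(t)$ with sums of squares $\sigma,\sigma'$ of degree at most $4M$.
\end{proof}

By Lemma~\ref{Lem:absorb}, an identity that holds on $B$ up to a uniform error $\varepsilon$ can be made exact by adding $O(\varepsilon)$.
In view of~\eqref{sm2}, it remains to find a smooth sum of squares whose Gram kernel is bounded in $C^4$.

\section{Nonlinear construction}
\label{Sec:Nonlinear}
In this section, we state the decomposition lemma and derive the upper bounds from it.

\subsection{Decomposition into squares}
The point of the following lemma is that its estimate does not deteriorate as $\inf\Phi\to0$.
The proof is given in Section~\ref{Sec:Key}.

\begin{lemma}
\label{Lem:key}
Let $D\ge0$, and mark any subset of the coordinates of $\R^D$.
Let $\Phi\in C^\infty(\R^D)$ be symmetric, with $\inf\Phi>0$ and $\|\Phi\|_{C^{D+5}}<\infty$.
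Then there is a locally finite family of smooth admissible functions $\varphi_j$, with Gram kernel $H$, such that
\begin{equation*}
\Phi=\sum_j\varphi_j^2,\qquad\|H\|_{C^4(\R^D\times\R^D)}\le C_D\|\Phi\|_{C^{D+5}(\R^D)}.
\end{equation*}
\end{lemma}

\begin{remark}
In general, only two derivatives of the functions $\varphi_j$ can be controlled; see~\cite{BBCP}.
The Gram kernel behaves better for the following reason.
A function $\varphi_j$ that varies on a length scale $\rho$ will have size $O(\rho^2)$.
The product $\varphi_j(z)\varphi_j(z')$ then has size $O(\rho^4)$ and can be differentiated four times without loss.
Related bounds for products of derivatives in the Fefferman--Phong decomposition were obtained by Lerner and Morimoto~\cite{LM}.
\end{remark}

\subsection{Convergence analysis}
We first work in the variables $\xi$.

\begin{proposition}
\label{Prop:main}
Let $F$ be a symmetric polynomial of degree at most $d$ that is nonnegative on $Y$.
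If $X$ is regular, then
\begin{equation}
\label{certificate}
F^\flat+C(d/r)^4\|F\|_{2B}\in\cQ_{Cr},\qquad r\ge d.
\end{equation}
If we assume only that the zeros of $F$ on $Y$ lie over regular points, then~\eqref{certificate} holds with $C$ depending also on $F$.
\end{proposition}
\begin{proof}
Normalize $\|F\|_{2B}=1$ and put $\varepsilon=(d/r)^4\le1$.
Bernstein's inequality gives $|\partial^\alpha F|\le C_\alpha d^{|\alpha|}$ on $\frac32B$.
We claim that
\begin{equation}
\label{identity}
F+\varepsilon=\sum_j\varphi_j^2+\sum_lb_lG_l\quad\text{on }B
\end{equation}
for finitely many smooth admissible $\varphi_j$, with Gram kernel $H$, and smooth symmetric $b_l$ such that
\begin{equation}
\label{bounds}
|\partial^\alpha H|\lesssim d^{|\alpha|},\qquad|\partial^\alpha b_l|\lesssim d^{|\alpha|+1},\qquad|\alpha|\le4.
\end{equation}
It suffices to prove this on a fixed symmetric neighborhood of each $\xi^0\in B$ with $s^0\ge0$.
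Indeed, finitely many such neighborhoods cover $B$.
Choose smooth symmetric $\chi_\nu$ subordinate to them with $\sum_\nu\chi_\nu^2=1$ on $B$.
Multiplying the local functions $\varphi_j$ by $\chi_\nu$ and the local $b_l$ by $\chi_\nu^2$, and summing the identities, we obtain~\eqref{identity} and~\eqref{bounds}.

If $\xi^0\notin Y$, take no squares and $b_l=(F+\varepsilon)G_l/|G|^2$.

If $\xi^0\in Y$ lies over a regular point, use the chart~\eqref{chart} and write $\widehat F=F\circ\Theta^{-1}$.
Then
\begin{equation*}
\widehat F(z,w)=\widehat F(z,0)+\sum_lb_lw_l,\qquad b_l=\int_0^1(\partial_{w_l}\widehat F)(z,tw)\,dt,
\end{equation*}
and $\widehat F(z,0)\ge0$.
Let $\chi\ge0$ be a fixed radial cutoff with small support that equals $1$ near $z=0$, and set $\Phi=\varepsilon+\chi\widehat F(\cdot,0)$.
The function $\Phi(\cdot/d)$ is symmetric and has $C^{D+5}$-norm $\lesssim1$.
Apply Lemma~\ref{Lem:key} to it, undo the dilation, and compose with $\xi\mapsto z$.
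This gives~\eqref{identity} and~\eqref{bounds} near $\xi^0$, with the required parities in $s_1,\dots,s_a$.
The other $s_i$ stay away from zero near $\xi^0$, and we extend all functions evenly in these variables.

Under the weaker hypothesis, there remain points $\xi^0\in Y$ with $F(\xi^0)>0$.
There we take the single function $\sqrt{F+\varepsilon}$, on a neighborhood and with bounds that depend on $F$ but not on $\varepsilon$.
The claim is proved.

Now consider the symmetric polynomial
\begin{equation}
\label{remainder}
R=F-\sum_j(L_r\varphi_j)^2-\sum_lG_lL_rb_l,
\end{equation}
which has degree $\lesssim r$.
Let $e=\sum_lb_lG_l$.
Since $e(\xi)=F(\xi)+\varepsilon-H(\xi,\xi)$, we have $\|e\|_{C^4}\lesssim d^4$.
By~\eqref{identity},
\begin{equation*}
R=-\varepsilon+\sum_j\big(\varphi_j^2-(L_r\varphi_j)^2\big)+(e-L_re)+\sum_l\big(L_r(G_lb_l)-G_lL_rb_l\big).
\end{equation*}
Lemma~\ref{Lem:smooth} and~\eqref{bounds} yield $\|R\|_B\lesssim\varepsilon$.

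Write $R(x,s)=\widetilde R(x,t)$ with $t_i=2s_i^2-1$.
Then $\widetilde R$ is a polynomial with $\|\widetilde R\|_B=\|R\|_B$, so $C\varepsilon+\widetilde R\in\cM_{Cr}$ by Lemma~\ref{Lem:absorb}.
Substitute $t_i=2g_i-1$.
By~\eqref{normal}, the polynomials $1-x_j^2$ and
\begin{equation*}
1-t_i^2=4g_i(1-g_i)^2+4g_i^2(1-g_i)
\end{equation*}
are fixed elements of $\cQ$.
Hence $C\varepsilon+R^\flat\in\cQ_{Cr}$.
Together with~\eqref{remainder} and~\eqref{descent}, this proves~\eqref{certificate}.
\end{proof}

\begin{theorem}
\label{Thm:rate}
Suppose that Assumption~\ref{Ass:arch} holds, with the normalization~\eqref{normal}.
\begin{enumerate}[label=(\alph*)]
\item If every minimizer of $f$ on $X$ is a regular point, then $\fmin-f_r=O(r^{-4})$ as $r\to\infty$.
\item If $X$ is regular, then every $f$ of degree at most $d$ satisfies
\begin{equation*}
\fmin-f_r\le C(d/r)^4\|f\|_{[-2,2]^n},\qquad r\ge Cd.
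\end{equation*}
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Proposition~\ref{Prop:main} to $F(x,s)=f(x)-\fmin$, with $\lfloor r/C\rfloor$ in place of $r$.
\end{proof}

\begin{remark}
Regularity cannot be omitted.
For $f=1-x^2$ and the single constraint $(1-x^2)^3\ge0$, Stengle~\cite{Stengle} showed that the error is at least of order $r^{-2}$.
\end{remark}

The norm in Theorem~\ref{Thm:rate}(b) may exceed $\|f\|_X$ by a factor exponential in $d$.
The following extension lemma removes this loss.

\begin{lemma}
\label{Lem:extension}
Let $X$ be regular and $A\ge1$.
Suppose that $\deg f\le d$ and $\|f\|_{[-1,1]^n}\le A^d\|f\|_X$.
Then there are symmetric polynomials $a_l$ of degree at most $C_Ad$ such that $F=f+\sum_la_lG_l$ satisfies $\|F\|_{2B}\le2\|f\|_X$.
\end{lemma}
\begin{proof}
In this proof, constants may depend on $A$, and we assume $\|f\|_X=1$.
Let $\pi$ be the nearest-point projection onto $Y$.
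Since $G$ is a submersion along $Y$, the map $(\pi,G)$ is an analytic diffeomorphism from a neighborhood of $Y$ onto $Y\times\{|w|<2\delta\}$ for small $\delta>0$.
Denote its inverse by $\Xi$.
For small $\delta$, this neighborhood contains $V=\{\xi\in2B:|G(\xi)|\le\delta\}$.
On $V$, we have
\begin{equation*}
f=f\circ\pi+\sum_lb_lG_l,\qquad b_l(\xi)=\int_0^1\partial_{w_l}(f\circ\Xi)(\pi(\xi),tG(\xi))\,dt.
\end{equation*}
A polynomial of degree $k$ that is bounded by $1$ on a fixed real ball is bounded by $C^k$ on any fixed bounded complex set.
Consequently, the $b_l$ extend holomorphically to a fixed complex neighborhood of $V$ and are bounded there by $C^d$.

We use the Bernstein--Walsh--Siciak theorem~\cite{Siciak} in the following form.
For a compact set $V\subset\R^N$ and a complex neighborhood $\Omega$ of $V$, there are $C$ and $\kappa<1$ such that every bounded holomorphic $b$ on $\Omega$ lies within $C\kappa^k\|b\|_\Omega$, on $V$, of a polynomial of degree $k$.
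We thus find polynomials $\widetilde b_l$ of degree $\lesssim d$ such that $F_0=f-\sum_l\widetilde b_lG_l$ satisfies $\|F_0\|_V\le2$.
Since $V$ contains a ball, $\|F_0\|_{2B}\le C^d$.

Let $\Lambda=\max_{2B}|G|^2$.
For a sufficiently large fixed integer $k$, the polynomial $F_0(1-|G|^2/\Lambda)^{kd}$ is bounded by $2$ on both $V$ and $2B\setminus V$.
It has the form $f+\sum_la_lG_l$ with $\deg a_l\lesssim d$.
Averaging over the sign changes of $s$ makes the $a_l$ symmetric.
\end{proof}

\begin{theorem}
\label{Thm:degree}
Suppose that Assumption~\ref{Ass:arch} and one of the following conditions hold:
\begin{itemize}
\item $X$ is regular, and there are no equality constraints.
\item $X$ is the sphere~\eqref{sphere}.
\end{itemize}
Then every $f$ of degree at most $d$ satisfies
\begin{equation*}
\fmin-f_r\le C(d/r)^4(\fmax-\fmin),\qquad r\ge Cd.
\end{equation*}
If $\fmin>0$, then $f\in\cQ_r$ for all $r\ge Cd\,(\fmax/\fmin)^{1/4}$.
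\end{theorem}
\begin{proof}
In the first case, $X$ contains a ball, so $f-\fmin$ satisfies the hypothesis of Lemma~\ref{Lem:extension} with a fixed $A$.
In the second case, homogenize the even and odd parts of $f-\fmin$ using powers of $|x|^2$.
This changes the polynomial by a multiple of $h_1$ of degree at most $d$.
The two resulting forms are bounded by $\fmax-\fmin$ on the sphere, so the hypothesis holds again.
Lemma~\ref{Lem:extension} and Proposition~\ref{Prop:main} now give
\begin{equation*}
f-\fmin+C(d/r)^4(\fmax-\fmin)\in\cQ_r,\qquad r\ge Cd,
\end{equation*}
which implies both assertions.
\end{proof}

\section{Lower bounds}
\label{Sec:Lower}
In this section, $X$ is regular, and we show that the exponent $4$ is optimal.
It is classical that a leading Taylor form which is not a sum of squares obstructs exact representations; see, for example,~\cite{BBCP}.
We make this obstruction quantitative by magnifying a certificate at a scale slightly below $1/r$.

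We use the tangential Markov inequality of~\cite{BLMT}: on a compact smooth algebraic submanifold $Y\subset\R^N$ without boundary, $|\partial_vp|\le C_Y(\deg p)\|p\|_Y$ for all polynomials $p$ and unit tangent vectors $v$.
The tangent spaces of our $Y$ are spanned by polynomial vector fields, namely the columns of $\det(dG\,dG^{\mathrm T})$ times the orthogonal projector onto $\ker dG$.
Iterating the inequality with these fields, we obtain in the chart~\eqref{chart}
\begin{equation}
\label{markov}
\big|\nabla_z^3\,p(\Theta^{-1}(z,0))\big|\lesssim(\deg p)^3\|p\|_Y\quad\text{near }z=0.
\end{equation}
Taking scalar products with unit vectors extends~\eqref{markov} to vectors of polynomials, with a constant independent of their length.

\begin{lemma}
\label{Lem:blowup}
Fix $\xi^0$ and $\Theta$ as in~\eqref{chart}.
Let $r_\nu\ge1$ and $\eta_\nu>0$ satisfy $r_\nu\eta_\nu\to0$.
Suppose that $F_\nu\in\cQ_{r_\nu}$ satisfy $F_\nu\lesssim(|\xi-\xi^0|+\eta_\nu)^4$ on $Y$ and
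\begin{equation*}
\eta_\nu^{-4}F_\nu(\Theta^{-1}(\eta_\nu z,0))\to W(z),\qquad z\in\R^D.
\end{equation*}
Then $W$ is a sum of squares of admissible polynomials of degree at most two.
\end{lemma}
\begin{proof}
We omit the index $\nu$.
On $Y$, we have $F=|P|^2$ for a vector $P$ of admissible polynomials of degree $\lesssim r$.
With $T_k$ the Chebyshev polynomial, set
\begin{equation*}
q(\xi)=\prod_{i=1}^N\Big(\frac{T_{2r+1}(t_i)}{(2r+1)t_i}\Big)^2,\qquad t=\frac{\xi-\xi^0}2.
\end{equation*}
This polynomial is even in $s_1,\dots,s_a$.
Since $|T_{2r+1}(\sin\theta)|=|\sin((2r+1)\theta)|$, we have $0\le q\lesssim(1+r|\xi-\xi^0|)^{-2}$ on $B$, and $q\to1$ when $r|\xi-\xi^0|\to0$.
It follows that $\|qP\|_Y\lesssim r^{-2}$.

Let $\Pi$ be the second-order Taylor polynomial at $z=0$ of the map
\begin{equation*}
z\mapsto\eta^{-2}(qP)(\Theta^{-1}(\eta z,0)).
\end{equation*}
Its components are admissible.
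By~\eqref{markov}, the Taylor remainder is $O(r\eta|z|^3)$, so $|\Pi(z)|^2\to W(z)$ for every $z$.
As the degrees are bounded, the coefficients converge as well.

For each admissible parity, collect the corresponding components of $\Pi$ in a positive semidefinite Gram matrix, using a basis that is orthonormal in $L^2([-1,1]^D)$.
The traces of these matrices add up to $\int_{[-1,1]^D}|\Pi|^2$, which is bounded.
A convergent subsequence gives the required representation of $W$.
\end{proof}

\begin{theorem}
\label{Thm:lower}
Suppose that Assumption~\ref{Ass:arch} holds and that $X$ is regular of dimension $D$.
The following statements hold for all $r\ge1$.
\begin{enumerate}[label=(\alph*)]
\item If $g_1$ and $g_2$ have a common zero in $X$, then $f=g_1g_2$ satisfies $\fmin-f_r\gtrsim r^{-4}$.
There is also a polynomial of degree at most four with this property.
\item If $D\ge4$, then there is a quartic polynomial $f$ with $\fmin-f_r\gtrsim r^{-4}$.
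\item If $D\ge3$, then
\begin{equation*}
E_r:=\sup\{\fmin-f_r:\deg f\le4,\ \|f\|_{[-2,2]^n}\le1\}\gtrsim r^{-4}.
\end{equation*}
\end{enumerate}
In the second assertion of {\rm(a)}, the polynomial may depend on $r$ when $D=3$, subject to the normalization in {\rm(c)}.
Parts {\rm(b)} and {\rm(c)} also hold for the Schm\"udgen-type hierarchy.
\end{theorem}
\begin{proof}
In each case, we use polynomials with minimum zero.
If the asserted bound fails, there are $r_\nu\ge1$ and $\varepsilon_\nu>0$ with $r_\nu^4\varepsilon_\nu\to0$ and $f+\varepsilon_\nu\in\cQ_{r_\nu}$.
Put $\eta_\nu=\varepsilon_\nu^{1/8}r_\nu^{-1/2}$, so that
\begin{equation}
\label{scales}
r_\nu\eta_\nu\to0,\qquad\varepsilon_\nu\eta_\nu^{-4}\to0.
\end{equation}
We apply Lemma~\ref{Lem:blowup} to $F_\nu=f+\varepsilon_\nu$.

For (b), the chart~\eqref{chart} shows that there is a point $x^0\in X$ with no active inequality.
At such a point, $z=u(x)$.
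The quartic form
\begin{equation}
\label{CL}
W_0(z)=z_1^2z_2^2+z_2^2z_3^2+z_3^2z_1^2+z_4^4-4z_1z_2z_3z_4
\end{equation}
of Choi and Lam~\cite{CL} is nonnegative and is not a sum of squares.
For $f=W_0(u_1,\dots,u_4)$, the limit in Lemma~\ref{Lem:blowup} is $W_0$, a contradiction.

For (c), use $f^\eta=W_0(u_1,u_2,u_3,\eta)$ with small $\eta>0$.
These polynomials have bounded norms, and their minimum is zero because $W_0(1,1,1,1)=0$.
If $\inf_rr^4E_r=0$, we can choose $r_\nu$ and $\varepsilon_\nu$ that work for all small $\eta$ at once, and then take $\eta=\eta_\nu$.
The limit is $W_0(z_1,z_2,z_3,1)$, which is not a sum of squares either.
No coordinate of $z$ is marked in these two arguments.
Since products of the $g_i$ are squares on $Y$, they apply equally to the Schm\"udgen-type hierarchy.

For (a), let $x^0$ be the common zero.
On $Y$, we have $g_1g_2=s_1^2s_2^2$, so $W=z_1^2z_2^2$.
In any representation of $W$ as a sum of squares, each squared polynomial vanishes on $\{z_1z_2=0\}$ and is thus a constant multiple of $z_1z_2$.
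This is odd in two marked coordinates and is not admissible, a contradiction.

The second assertion of (a) follows from (b) and (c) when $D\ge3$, so let $D=2$.
Then $(g_1,g_2)$ are local coordinates at $x^0$ on $\{h_1=\dots=h_\ell=0\}$.
Put $y=x-x^0$ and $\lambda_i=\nabla g_i(x^0)\cdot y$, and let $p$ be the cubic Taylor polynomial of $g_1g_2$ at $x^0$.
For large $A$, the quartic $f=p+A|y|^4$ satisfies $f\ge g_1g_2\ge0$ on $X$, and $f(x^0)=0$.
Moreover, $f=\lambda_1\lambda_2+O(|y|^3)$.
On $Y$ near $\xi^0$, we have $|y|\lesssim|z|^2$ and $\lambda_i=z_i^2+O(|z|^4)$.
The limit is again $z_1^2z_2^2$, and we conclude as before.
\end{proof}

Theorems~\ref{Thm:rate} and~\ref{Thm:lower} show that $E_r\approx r^{-4}$ for large $r$ on every regular set that has dimension at least three or has a corner, meaning a point with two active inequalities.
In dimension at least three, admitting products of constraints does not improve the worst-case order.

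\section{Examples}
\label{Sec:Examples}
In this section, we specialize the results to the two problems of Section~\ref{Sec:Introduction}.
Theorem~\ref{Thm:degree} applies in the same way to the ball and the simplex, where the order $r^{-4}$ is attained for $n\ge3$ and $n\ge2$, respectively.

\subsection{The cube}
For~\eqref{cube}, the dependence on $d$ and $r$ is optimal simultaneously.
This closes the gap between the bounds of~\cite{BS,GKV}.

\begin{corollary}
\label{Cor:cube}
Consider~\eqref{cube} with $n\ge2$.
For $d\ge4$ and $r\ge Cd$,
\begin{equation*}
\sup\{\fmin-f_r:\deg f\le d,\ \fmax-\fmin\le1\}\approx(d/r)^4,
\end{equation*}
with constants depending only on $n$.
\end{corollary}
\begin{proof}
The upper bound is Theorem~\ref{Thm:degree}.
For the lower bound, let $k=\lfloor d/4\rfloor$ and
\begin{equation*}
f=(1-T_k(x_1)^2)(1-T_k(x_2)^2).
\end{equation*}
Then $\fmin=0$ and $\fmax=1$; the case $k=1$ is the example of~\cite{BS}.
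Parametrize $Y$ by $(x_i,s_i)=(\cos\theta_i,\sin\theta_i)$.
We have
\begin{equation*}
k^{-4}f=k^{-4}\sin^2(k\theta_1)\sin^2(k\theta_2)\le s_1^2s_2^2.
\end{equation*}
If the lower bound fails, then $k_\nu^{-4}f+\varepsilon_\nu\in\cQ_{r_\nu}$ along a sequence with $k_\nu\le r_\nu$ and $r_\nu^4\varepsilon_\nu\to0$.
Choose $\eta_\nu$ as in~\eqref{scales} and $x^0=(1,\dots,1)$.
Since $k_\nu\eta_\nu\to0$, the limit in Lemma~\ref{Lem:blowup} is $z_1^2z_2^2$, which we have seen to be impossible.
\end{proof}

\subsection{The sphere}
For fixed $n$ and $d$, the bounds of Reznick~\cite{Reznick} and of Fang and Fawzi~\cite{FF} for uniform denominators grow like $\fmax/\fmin$ and $(\fmax/\fmin)^{1/2}$, respectively.
The optimal exponent is $1/4$.

\begin{corollary}
\label{Cor:sphere}
Let $f$ be a positive definite form of degree $d$ in $n$ variables, with extreme values $\fmin$ and $\fmax$ on $S^{n-1}$.
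Then $|x|^{2k}f$ is a sum of squares of forms whenever
\begin{equation*}
k\ge C_n\,d\,(\fmax/\fmin)^{1/4}.
\end{equation*}
For $n\ge5$, the exponent $1/4$ cannot be lowered, even for $d=4$.
\end{corollary}
\begin{proof}
By Theorem~\ref{Thm:degree}, we have $f=\sum_jp_j^2$ on the sphere with $\deg p_j\le2t$, where $d\le t\lesssim d(\fmax/\fmin)^{1/4}$.
Since $f$ is even, we may replace each $p_j$ by its even and odd parts.
Homogenize these to degrees $2t$ and $2t-1$, and multiply the squares of the odd ones by $|x|^2$.
This represents $|x|^{4t-d}f$ as a sum of squares, and higher powers of $|x|^2$ follow.

Conversely, let $W_0=W_0(x_1,\dots,x_4)$ be the form~\eqref{CL}.
If $|x|^{2k}(W_0+\varepsilon|x|^4)$ is a sum of squares, then $W_0+\varepsilon\in\cQ_{2k+4}$.
The proof of Theorem~\ref{Thm:lower}(b), with $x^0=(0,\dots,0,1)$ and $u_i=x_i$, gives $k+2\gtrsim\varepsilon^{-1/4}$.
\end{proof}

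\section{Proof of Lemma~\ref{Lem:key}}
\label{Sec:Key}
We follow the induction on the dimension due to Fefferman and Phong~\cite{FP}, keeping track of parities and of the Gram kernel.
In this section, constants depend only on $D$.
Until the final proof, $D\ge1$ and $\Phi$ is as in Lemma~\ref{Lem:key} with $\|\Phi\|_{C^{D+5}}\le1$.

The patch size and the rescaled function at $y\in\R^D$ are
\begin{equation*}
\rho(y)=\max\{\Phi(y)^{1/4},|\nabla^2\Phi(y)|^{1/2}\},\qquad\Phi_y(v)=\rho(y)^{-4}\,\Phi(y+\rho(y)v),
\end{equation*}
where the Hessian is measured in the operator norm.
The function $\rho$ is symmetric, $\inf\rho>0$, and $\rho\lesssim1$.
By construction,
\begin{equation}
\label{unit}
\max\{\Phi_y(0),|\nabla^2\Phi_y(0)|\}=1.
\end{equation}

\begin{lemma}
\label{Lem:scale}
The $C^{D+5}$-norm of $\Phi_y$ on the unit ball is $\lesssim1$, and
\begin{equation}
\label{glaeser}
|\nabla\Phi_y(0)|\lesssim\Phi_y(0)^{1/2},\qquad\nabla^2\Phi_y(0)\succeq-C\,\Phi_y(0)^{1/2}I.
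\end{equation}
Moreover, there is $c_0>0$ such that $\frac12\le\rho(z)/\rho(y)\le2$ whenever $|z-y|\le c_0\rho(y)$.
\end{lemma}
\begin{proof}
The derivatives of $\Phi_y$ of orders $4$ through $D+5$ are bounded because $\rho\lesssim1$.
Since $\Phi_y(\pm v)\ge0$, Taylor's formula and~\eqref{unit} show that the odd polynomial
$\nabla\Phi_y(0)\cdot v+\frac16\nabla^3\Phi_y(0)[v,v,v]$
is bounded on the unit ball.
Its coefficients are therefore bounded, and the first assertion follows.

For a unit vector $e$ and $|t|\le1$, we now have
\begin{equation*}
0\le\Phi_y(0)+t\,\partial_e\Phi_y(0)+Ct^2,\qquad0\le2\Phi_y(0)+t^2\partial_e^2\Phi_y(0)+Ct^4.
\end{equation*}
The choices $t=\pm\Phi_y(0)^{1/2}$ and $t=\Phi_y(0)^{1/4}$ give~\eqref{glaeser}.
Finally,
\begin{equation*}
\frac{\rho(y+\rho(y)v)}{\rho(y)}=\max\{\Phi_y(v)^{1/4},|\nabla^2\Phi_y(v)|^{1/2}\}.
\end{equation*}
By~\eqref{unit} and the first assertion, this lies in $[\frac12,2]$ for small $|v|$.
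\end{proof}

The following dichotomy resembles the one in~\cite{Park}, from which we borrow the name.
Here the distinguished direction is determined by the Hessian.

\begin{definition}
\label{Def:biased}
Let $0<\beta<1$.
The function $\Phi$ is \emph{$\beta$-biased at $y$} if $\Phi_y(0)<\beta$.
\end{definition}

At a biased point, $\Phi_y$ is strictly convex in one direction, and minimizing along that direction splits off a square.

\begin{lemma}
\label{Lem:split}
There are $\beta,c_1>0$ with the following property.
Let $y\in\R^D$, and let $\mathcal I$ be a set of marked indices such that $y_i=0$ for $i\in\mathcal I$.
Among the coordinates of $v$, mark only those in $\mathcal I$.
\begin{enumerate}[label=(\alph*)]
\item If $\Phi$ is not $\beta$-biased at $y$, then $\Phi_y=\varphi^2$ for $|v|\le c_1$.
\item If $\Phi$ is $\beta$-biased at $y$, then, after rotating the unmarked coordinates and reordering, we have $v=(v',t)$ and
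\begin{equation*}
\Phi_y(v)=\varphi(v)^2+\Psi(v'),\qquad|v|\le c_1.
\end{equation*}
Here $\Psi\in C^\infty(\R^{D-1})$ is symmetric, $\inf\Psi>0$, and $\|\Psi\|_{C^{D+4}}\lesssim1$.
\end{enumerate}
In both cases, $\varphi$ is smooth and admissible, and its $C^4$-norm on $\{|v|\le c_1\}$ is $\lesssim1$.
\end{lemma}
\begin{proof}
Note that $\Phi_y$ is symmetric.
We begin with (b).
For small $\beta$, \eqref{unit} and~\eqref{glaeser} imply that $1$ is an eigenvalue of $\nabla^2\Phi_y(0)$.
This matrix commutes with the sign changes of the marked coordinates.
Hence a corresponding eigenvector can be chosen either along a marked axis or orthogonal to all marked axes.
We take it as the direction of $t$.

By Lemma~\ref{Lem:scale}, there is $c\in(0,\frac12)$ such that $\partial_t^2\Phi_y\ge\frac12$ for $|v'|,|t|\le c$.
Using~\eqref{glaeser}, choose $\beta$ and $c_1\le c/2$ so small that $|\partial_t\Phi_y(v',0)|\le c/4$ for $|v'|\le2c_1$.
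For these $v'$, the function $\partial_t\Phi_y(v',\cdot)$ has exactly one zero $\tau(v')$ in $[-c,c]$, and $|\tau(v')|\le c/2$.
By the implicit function theorem, $\tau$ is smooth with $\|\tau\|_{C^{D+4}}\lesssim1$.
By uniqueness, it is symmetric.
Taylor's formula gives
\begin{equation*}
\Phi_y(v',t)=\Phi_y(v',\tau(v'))+(t-\tau(v'))^2E(v),
\end{equation*}
where
\begin{equation*}
E(v)=\int_0^1(1-\lambda)\,(\partial_t^2\Phi_y)\big(v',\tau(v')+\lambda(t-\tau(v'))\big)\,d\lambda\ge\frac14.
\end{equation*}
Since $D+5\ge6$, the function $\varphi=(t-\tau)\sqrt E$ has $C^4$-norm $\lesssim1$.
If $t$ is unmarked, then $\varphi$ is symmetric.
If $t$ is marked, then $\tau=0$ and $E$ is symmetric, so $\varphi$ is odd in $t$ and even in the other marked coordinates.
Finally, put
\begin{equation*}
\Psi(v')=\chi(v')\,\Phi_y(v',\tau(v'))+1-\chi(v'),
\end{equation*}
where $0\le\chi\le1$ is a radial cutoff supported in $\{|v'|<2c_1\}$ and equal to $1$ for $|v'|\le c_1$.
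This proves (b).

In case (a), after decreasing $c_1$, we have $\Phi_y\ge\beta/2$ for $|v|\le c_1$, and we take $\varphi=\sqrt{\Phi_y}$.
\end{proof}

It remains to join the local decompositions.

\begin{proof}[Proof of Lemma~\ref{Lem:key}]
For $D=0$, take the square root.
Let $D\ge1$, assume the lemma in dimension $D-1$ for every choice of marked coordinates, and normalize $\|\Phi\|_{C^{D+5}}=1$.
Apply the induction hypothesis to the function $\Psi$ in Lemma~\ref{Lem:split}(b).
The resulting functions of $v'$ are admissible as functions of $v$.
Thus, in both cases of Lemma~\ref{Lem:split}, $\Phi_y$ is a finite sum of squares of admissible functions on $\{|v|\le c_1\}$, with a Gram kernel of $C^4$-norm $\lesssim1$.

Fix a small $\delta>0$.
For $y\in\R^D$, let
\begin{equation*}
\omega_y=\{z:|z-y|_\infty<\delta\rho(y)\},
\end{equation*}
and let $\Omega_y$ be the union of the images of $\omega_y$ under all sign changes of the marked coordinates.
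Let $\mathcal I$ be the set of marked indices with $|y_i|\le\delta\rho(y)$, and let $\bar y$ be obtained from $y$ by setting these coordinates to zero.
For small $\delta$, Lemma~\ref{Lem:scale} gives $\rho(\bar y)\approx\rho(y)$.
In addition, the ball of radius $c_1\rho(\bar y)$ about $\bar y$ contains $\omega_y$ and its reflections in the coordinates of $\mathcal I$.

On the union of these cubes, use the decomposition of $\Phi_{\bar y}$ associated with $\mathcal I$, scaled back to the variable $z$.
The cubes do not meet $\{z_i=0\}$ for any marked $i\notin\mathcal I$, so we may extend all functions evenly in those coordinates.
We obtain finitely many smooth admissible functions $\varphi_{y,j}$ on $\Omega_y$, with Gram kernel $H_y$, such that
\begin{equation}
\label{local}
\Phi=\sum_j\varphi_{y,j}^2\ \text{ on }\Omega_y,\qquad|\partial^\alpha H_y|\lesssim\rho(y)^{4-|\alpha|}\ \text{ on }\Omega_y\times\Omega_y,\quad|\alpha|\le4.
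\end{equation}

By Lemma~\ref{Lem:scale}, $\rho$ is slowly varying.
Hence there are a locally finite cover $(\omega_{y_\nu})$ of $\R^D$ with bounded overlap and a nonnegative partition of unity $\psi_\nu\in C_c^\infty(\omega_{y_\nu})$ with $|\partial^\alpha\psi_\nu|\lesssim\rho(y_\nu)^{-|\alpha|}$ for $|\alpha|\le4$~\cite[Section~1.4]{Hormander}.
Let $\widetilde\psi_\nu$ be the sum of the reflections of $\psi_\nu$ under all sign changes of the marked coordinates, and put
\begin{equation*}
\chi_\nu=\widetilde\psi_\nu\Big(\sum_\mu\widetilde\psi_\mu^2\Big)^{-1/2}.
\end{equation*}
The sets $\Omega_{y_\nu}$ also have bounded overlap, and $\rho\approx\rho(y_\nu)$ on $\Omega_{y_\nu}$.
Therefore the $\chi_\nu\in C_c^\infty(\Omega_{y_\nu})$ are symmetric, obey the same derivative bounds as the $\psi_\nu$, and satisfy $\sum_\nu\chi_\nu^2=1$.

The functions $\chi_\nu\varphi_{y_\nu,j}$ are admissible, and their squares add up to $\Phi$.
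Their Gram kernel is
\begin{equation*}
H(z,z')=\sum_\nu\chi_\nu(z)\chi_\nu(z')H_{y_\nu}(z,z').
\end{equation*}
By~\eqref{local}, a derivative of order $k\le4$ of the $\nu$th term is $\lesssim\rho(y_\nu)^{4-k}\lesssim1$.
Each point $(z,z')$ lies in the supports of boundedly many terms, so $\|H\|_{C^4}\lesssim1$.
\end{proof}

\section{Conclusion}
\label{Sec:Conclusion}
We have shown that the sum-of-squares hierarchy converges at the rate $r^{-4}$ when the minimizers are regular points.
This is the exact worst-case order on every regular set of dimension at least three and on every regular set with a corner.
The gain over the kernel method comes from choosing the squares patch by patch, depending on the objective, and applying linear operators only afterwards.

Two questions are not settled here.
First, for surfaces without corners, such as $S^2$ and the disk, the upper bound holds but we have no matching lower bound.
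Second, our constants grow at least exponentially with $n$, so the estimate of~\cite{FF} remains preferable when $r$ is comparable to $n$.
It would be interesting to know whether the rate $r^{-4}$ holds with constants polynomial in $n$.

\end{document}
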